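\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=5.6in,textheight=9in,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
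\newcommand{\Gg}{G^{\mathrm{geo}}}

\begin{document}

\title{The Tate Conjecture for Prym Varieties of\\ Artin--Schreier Pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tate conjecture is now known for abelian varieties over finite fields. We prove it, in every codimension, for a class of nonconstant abelian varieties over finitely generated fields of large characteristic. The class is closed under products, and contains Prym varieties of Artin--Schreier covers of arbitrary curves. Its Tate classes are not generated by divisors. They include Weil classes of arbitrarily large rank, and classes that cut out the exceptional group $G_2$.
\end{abstract}

\tableofcontents

\bigskip
Milne (2022) proved the Tate and standard conjectures for all powers of certain abelian varieties over finite fields, by reducing algebraic Hodge classes modulo $p$. Since then, the Hodge conjecture has been proved for CM abelian varieties (OpenAI 2026), and so the Tate conjecture holds for every abelian variety over a finite field (Milne 1999; see Milne 2026).

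Tate stated his conjecture over all finitely generated fields. Over function fields of characteristic $p$, it is known for divisors on abelian varieties (Zarhin, Mori), and hence whenever divisors generate the Tate classes. Broe and Jiang (2026) treat abelian fourfolds, using the cycles of Markman (2025). Here we treat abelian varieties of unbounded dimension, using cycles constructed directly in characteristic $p$.

Let $k$ be the algebraic closure of a finitely generated field of characteristic $p$, let $\Omega$ be an algebraic closure of $k(t)$, and let $\F$ be the algebraic closure of $\F_p$ in $k$. By a \emph{pencil} we mean the following data:
\begin{itemize}
\item a smooth projective connected curve $X$ over $k$, of genus $g$, with a point $\infty$;
\item functions $f$ and $\varphi$, regular on $X\smallsetminus\{\infty\}$, whose poles at $\infty$ have coprime orders $d$ and $e$ with $d>2e>0$ and $p\nmid d$;
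\item a connected abelian cover $Y\to X$ of degree prime to $p$, possibly trivial, branched at $s$ points other than $\infty$.
\end{itemize}
The \emph{size} of the pencil is $2g+d+s$. Let $C$ be the smooth projective cover of $Y_\Omega$ defined by
\[
y^p-y=f+t\varphi .
\]
The \emph{Prym variety} of the pencil is a complement, up to isogeny, of the Jacobian of $Y_\Omega$ in that of $C$.

\begin{theorem}\label{main}
For every integer $n_0$ there is an integer $p_0$ with the following property. Suppose that $p>p_0$. Let $P_1,\dots,P_r$ be the Prym varieties of pencils of size at most $n_0$, not necessarily distinct, and let $B$ be an abelian variety over $\F$. Then the Tate conjecture holds for
\[
P_1\times\dots\times P_r\times B_\Omega
\]
in every codimension and for every prime $\ell\neq p$.
\end{theorem}

The data $X,Y,f,\varphi$ need not be general, and the degree of $Y\to X$ is not bounded. For example, the theorem applies to the Jacobians of the curves $y^p-y=f(z^m)+tz^m$, where $f$ is any polynomial of degree $d\geq3$ over $k$, $p$ is large relative to $d$, and $m$ is prime to $p$. For the curve
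\[
y^p-y=z^{14}+tz^2,
\]
the group fixing the algebraic classes has $G_2$ as a simple factor. No Mumford--Tate group of a complex abelian variety has such a factor. The theorem falls well short of the Tate conjecture for all abelian varieties over function fields, which remains open.

The proof uses two families of cycles. The first represents determinants (Proposition~\ref{det}). It is a wildly ramified analogue of the cycles of Schoen (1988), and its geometry is that of Deligne's computation of the determinant of cohomology in rank one (see the appendix to Bloch and Esnault 2001). The second represents all invariant bilinear and trilinear forms (Proposition~\ref{forms}). It was suggested by the computation of third moments of exponential sums in Katz 2004. Starting from a theorem of Katz (1990), we show that these tensors determine the monodromy group. The occurrence of $G_2$ as a monodromy group is also due to Katz. The classes that remain live over $\F$, and for them we rely on the theorem of OpenAI.

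Throughout, $\Lambda$ is an algebraic closure of $\mathbb{Q}_\ell$, and sheaves, cohomology groups, cycles, and motives have coefficients in $\Lambda$. An abelian variety $A$ over $\Omega$ has a model over a finitely generated field $K$ with algebraic closure $\Omega$. A class in $H^{2i}(A)(i)$ is a \emph{Tate class} if an open subgroup of $\Gal(\Omega/K)$ fixes it, and the Tate conjecture says that such classes are algebraic. We fix a nontrivial character $\psi$ of $\F_p$, and write $\cL_\psi(h)$ and $\cL_\chi(h)$ for the Artin--Schreier and Kummer sheaves attached to a function $h$.

\section{Constant tensors}

\subsection*{The motivic and monodromy groups}

\begin{theorem}[OpenAI, Milne]\label{cm}
The Tate conjecture holds for abelian varieties over $\F$. On abelian varieties over $\Omega$, numerical and $\ell$-adic homological equivalence coincide.
\end{theorem}

\begin{proof}
Milne (1999, 2002) deduces these statements from the Hodge conjecture for CM abelian varieties, which is the main theorem of OpenAI 2026. See also Milne 2026.
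\end{proof}

It follows from this and Jannsen 1992 that the abelian varieties over $\Omega$ generate a semisimple tannakian category of motives, with algebraic correspondences as morphisms and $\ell$-adic cohomology as a fibre functor. We use the same letter for a motive and its cohomology. Let $M(A)\subset\GL(H^1(A))\times\Gm$ be the tannakian group of $H^1(A)\oplus\Lambda(1)$. A class on a power of $A$ is algebraic if and only if $M(A)$ fixes it.

Let $G(A)$ and $\Gg(A)$ be the identity components of the Zariski closures of $\Gal(\Omega/K)$ and $\Gal(\Omega/\F K)$ acting on $H^1(A)\oplus\Lambda(1)$. Then
\[
\Gg(A)\subset G(A)\subset M(A).
\]
The group $\Gg(A)$ acts trivially on $\Lambda(1)$, and it is semisimple (Deligne 1980, 1.3.9, 3.4.1). If $G(A)=M(A)$, then the Tate conjecture holds for the powers of $A$ and their isogeny factors.

\subsection*{A criterion for the Tate conjecture}

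We call a motive \emph{constant} if it lies in the tannakian subcategory generated by the abelian varieties over $\F$. We call an element of a motive $N$ \emph{constant} if it lies in the image of a morphism from a constant motive to $N$. Algebraic classes are constant, and the constant elements of $N$ form a subspace that is functorial in $N$.

\begin{lemma}\label{fixed}
The elements of $H^1(A)$ fixed by $\Gg(A)$ are constant.
\end{lemma}

\begin{proof}
After enlarging $K$, we may suppose that the closure of $\Gal(\Omega/\F K)$ is connected, and that $A$ spreads out to an abelian scheme over a normal geometrically connected variety over $\F_q$ with function field $K$ and a rational point $x$. The fixed subspace $I$ is a representation of $\Gal(\F/\F_q)$, and it embeds equivariantly into $H^1(A_x)$. As Frobenius acts semisimply, there is a $\Gal(\Omega/K)$-equivariant map $H^1(A_x)\to H^1(A)$ with image $I$. By the theorem of Zarhin and Mori (Moret-Bailly 1985, XII), every equivariant map is a $\Lambda$-linear combination of maps induced by homomorphisms of abelian varieties.
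\end{proof}

\begin{proposition}\label{criterion}
Suppose that $\Gg(A)$ is the subgroup of $\GL(H^1(A))$ fixing some finite set of constant tensors. Then the Tate conjecture holds for $A\times B_\Omega$ for all abelian varieties $B$ over $\F$.
\end{proposition}

\begin{proof}
Enlarge $B$ so that its motive generates the finitely many constant motives involved, and let $A'=A\times B_\Omega$. The group $G(B_\Omega)$ is a torus, hence is determined by its invariants, and so it equals $M(B_\Omega)$ by Theorem~\ref{cm}. Therefore $G(A')$ maps onto $M(B_\Omega)$. The kernel of $M(A')\to M(B_\Omega)$ fixes the given tensors, and so it is contained in $\Gg(A)\times1=\Gg(A')$. Hence $G(A')=M(A')$.
\end{proof}

\section{Algebraic classes}

In this section we require only that $p$ be odd.

\subsection*{The motives of a pencil}

The cover $C\to X_\Omega$ is Galois with group $\F_p\times\Gal(Y/X)$. For the Prym variety $P$, the motive $H^1(P)$ is the sum of the eigenspaces in $H^1(C)$ of the characters that are nontrivial on $\F_p$. We call these summands \emph{elementary motives}. After multiplying $f$ and $\varphi$ by an element of $\F_p^\times$, we can write an elementary motive as
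\begin{equation}\label{elem}
V=H^1_c(U_\Omega,\cL),\qquad \cL=\cL_\psi(f+t\varphi)\otimes\cK,\qquad U=X\smallsetminus(\{\infty\}\cup S).
\end{equation}
Here $\cK$ is a lisse sheaf of rank one on $U$, of finite order prime to $p$, that is ramified at each point of $S$. From now on, $S=\{x_1,\dots,x_s\}$; this $s$ is at most that of the pencil. The sheaf $\cL$ is trivialized by a finite \'etale cover $\tilde U$ of $U_\Omega$, whose smooth compactification is a quotient of $C$. When only $V$ is under discussion, we call this quotient $C$ again.

Because $\cL$ is ramified at all the missing points, $V=H^1(U_\Omega,\cL)$, and $V$ is pure of weight $1$. The Euler--Poincar\'e formula shows that its dimension is
\[
n=2g-1+d+s.
\]
The Swan conductor of $\cL$ does not change when $t$ is specialized, and so $V$ is the generic fibre of a lisse sheaf $\cV$ on the $t$-line $\A^1_k$.

\subsection*{Determinants}

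\begin{proposition}\label{det}
For an elementary motive $V$ of dimension $n$, the motive $\bigwedge^nV$ is constant.
\end{proposition}

\begin{proof}
We work over $\Omega$, and put $F=f+t\varphi$. The sheaf $\cL^{\boxtimes n}$ descends to a lisse sheaf $\cL^{(n)}$ on $\Sym^nU$, and the K\"unneth formula gives
\[
H^n_c(\Sym^nU,\cL^{(n)})=\textstyle\bigwedge^nV\subset V^{\otimes n}.
\]

\emph{Step 1: the sheaf on a linear system.} Let $Z_L$ be a nonempty fibre of $\Sym^nU\to\Pic^n(X)$, and choose a section $\sigma_0$ of $L$ whose divisor lies in $Z_L$. Every point of $Z_L$ is the divisor of a unique section $h\sigma_0$ with $h(\infty)=1$. In terms of a local parameter $z$ at $\infty$, write
\[
F=\sum_{i\leq d}a_iz^{-i},\qquad h=1+c_1z+c_2z^2+\cdots,\qquad u_j=h(x_j).
\]
By the residue theorem, the sum of the values of $F$ on $\dv(h\sigma_0)$ differs by a constant from $\Phi=-\Res_\infty(F\,dh/h)$. Give $c_i$ the weight $i$. Then
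\begin{equation}\label{Phi}
\Phi=-da_dc_d+\frac{da_d}{2}\sum_{i=1}^{d-1}c_ic_{d-i}+\cdots,
\end{equation}
where each omitted monomial has weight $<d$, or has weight $d$ and degree $\geq3$.

Write $\cK=\cL_\chi(\gamma)$, where $\chi$ has order $\nu$ and $\gamma$ is a rational function whose order at each point of $U$ is divisible by $\nu$. After multiplying $\gamma$ by a $\nu$th power, we may suppose that $\dv(\gamma)$ is disjoint from $\dv(\sigma_0)$. On the dense open subset of $Z_L$ where $\dv(h\sigma_0)$ also avoids $\dv(\gamma)$, Weil reciprocity shows that $\gamma(\dv h)$ is the product of $\prod_ju_j^{\ord_{x_j}\gamma}$ and the $\nu$th power of a unit. A lisse sheaf on a smooth variety is determined by its restriction to a dense open subset, and so
\begin{equation}\label{onZ}
\cL^{(n)}|Z_L\simeq\cL_\psi(\Phi)\otimes\bigotimes_j\cL_{\chi_j}(u_j),\qquad \chi_j=\chi^{\ord_{x_j}\gamma}\neq1 .
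\end{equation}

\emph{Step 2: only one fibre contributes.} Let $\mathfrak m=(d+1)\infty+\sum x_j$, and let $\omega_X$ be the canonical sheaf. Note that $L(-\mathfrak m)$ has degree $2g-2$. If $L\not\simeq\omega_X(\mathfrak m)$, then $H^1(X,L(-\mathfrak m))=0$, and so
\[
Z_L\simeq\A^{g-1}\times\A^d\times\Gm^s,
\]
with $c_1,\dots,c_d$ and $u_1,\dots,u_s$ as coordinates on the last two factors. By (\ref{Phi}) and (\ref{onZ}), the sheaf on $Z_L$ is an external product one of whose factors is $\cL_\psi(-da_dc_d)$ on $\A^1$. Hence its cohomology with compact supports vanishes. Let $Z$ be the fibre over $\omega_X(\mathfrak m)$. Proper base change now shows that restriction is an isomorphism
\begin{equation}\label{resZ}
\textstyle\bigwedge^nV\longrightarrow H^n_c(Z,\cL^{(n)}).
\end{equation}

\emph{Step 3: the remaining fibre.} The polar parts of a section of $\omega_X(\mathfrak m)$ are subject only to the condition that the residues sum to zero. Thus $Z$ is nonempty, and the only relation among $c_1,\dots,c_d,u_1,\dots,u_s$ on $Z$ has the form
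\[
c_d=l(c_1,\dots,c_{d-1})+\sum_j\lambda_ju_j,
\]
with $l$ of degree at most $1$ and all $\lambda_j\neq0$. Substitute this into (\ref{Phi}), apply Lemma~\ref{normal} of the Appendix, and rescale the $u_j$. We obtain an isomorphism
\[
Z\simeq\A^g\times T,\qquad T=\A^{d-1}\times\Gm^s,
\]
under which $\cL^{(n)}$ becomes the inverse image of the sheaf
\[
\cN=\bigotimes_{i=1}^{d-1}\cL_\psi(w_i^2)\otimes\bigotimes_{j=1}^s\big(\cL_\psi(u_j)\otimes\cL_{\chi_j}(u_j)\big)
\]
on $T$. This is an external product of $b=d-1+s$ sheaves on curves over $\F$. For each of them, $H^*_c=H^*$, and this is a line in degree $1$. Thus $\cN$ is trivialized by a finite \'etale cover $\tilde T$ that is open in a product $E$ of smooth projective curves over $\F$, and $N_0=H^b(T,\cN^\vee)$ is a constant motive of rank one, cut out of $H^b(E)$ by a character of the covering group. By (\ref{resZ}) and Poincar\'e duality, the pairing
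\begin{equation}\label{pairing}
\textstyle\bigwedge^nV\otimes N_0\longrightarrow\Lambda(-g-b),\qquad \alpha\otimes\beta\longmapsto\int_Z\alpha\cup\beta
\end{equation}
is nonzero.

\emph{Step 4: the cycle.} The scheme
\[
W=\tilde U^n\times_{\Sym^nU}Z\times_T\tilde T
\]
is finite and flat over $Z$, and finite over $\tilde U^n$. The inverse image of $\cL^{(n)}$ on $W$ has two trivializations, one from $\tilde U^n$ and one from $\tilde T$, and their ratio is locally constant. Weight the components of the fundamental cycle of $W$ by this ratio, push forward to $\tilde U^n\times\tilde T$, and take the closure in $C^n\times E$. The intersection number of the resulting cycle with $\alpha\otimes\beta$ is $\deg(W/Z)\int_Z\alpha\cup\beta$. Hence (\ref{pairing}) is a morphism of motives, and $\bigwedge^nV\simeq N_0^\vee(-g-b)$.
\end{proof}

\subsection*{Bilinear and trilinear forms}

\begin{proposition}\label{forms}
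Let $V_1,\dots,V_m$ be elementary summands of $H^1(A)$, where $A$ is a product of Prym varieties of pencils and $m=2$ or $3$. Let $\lambda$ be a linear form on $V=\bigotimes V_i$ that is fixed by $\Gg(A)$ and comes from a morphism of sheaves $\bigotimes\cV_i\to\cL_\psi(at)$ with $a\in k$. Then $\lambda$ is constant.
\end{proposition}

\begin{proof}
Use the notation (\ref{elem}) with indices. On the $k$-variety $U=\prod U_i$, let
\[
\mathcal M=\boxtimes_i\big(\cL_\psi(f_i)\otimes\cK_i\big),\qquad \sigma=\sum_i\varphi_i-a,
\]
and let $D$ be the reduced hypersurface $\sigma=0$. Consider the sheaf $\mathcal M\otimes\cL_\psi(t\sigma)$ on $U\times\A^1$. Its direct image with compact supports on $\A^1$ is the lisse sheaf $\cW=\bigotimes\cV_i\otimes\cL_\psi(-at)$, placed in degree $m$. The direct image of its restriction to $D\times\A^1$ is the constant complex $R\Gamma_c(D,\mathcal M)$. Thus restriction defines a map from $\cW$ to the constant sheaf $H^m_c(D,\mathcal M)$.

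On $(U\smallsetminus D)\times\A^1$, the sheaf $\mathcal M\otimes\cL_\psi(t\sigma)$ has no cohomology with compact supports, as one sees by projecting to the first factor. On taking cohomology in degree $m+2$, we find that restriction induces an isomorphism
\[
H^2_c(\A^1,\cW)\longrightarrow H^2_c\big(\A^1,H^m_c(D,\mathcal M)\big).
\]
In other words,
\begin{equation}\label{coinv}
H^m_c(D,\mathcal M)\ \text{is the largest constant quotient of}\ \cW .
\end{equation}
Let $\tilde D$ be the inverse image of $D_\Omega$ in $\prod\tilde U_i$. By (\ref{coinv}), $\lambda$ factors through the restriction map $V\to H^m_c(\tilde D)$.

If $m=2$, then $\tilde D$ is a curve, and so $\lambda$ is a linear combination of the integrals over the components of its closure in $C_1\times C_2$. Hence it is constant.

Suppose that $m=3$. Resolve the singularities of the closure of the surface $\tilde D$ in $C_1\times C_2\times C_3$, without changing the smooth locus $\tilde D^{\mathrm{sm}}$, to get a smooth projective surface $\bar D$. The singular points of $D$ have all their coordinates among the critical points of the $\varphi_i$. These are finite in number if the $\varphi_i$ are separable, which we now assume.\footnote{This holds when $p\nmid e_i$, and so in every case where the proposition is applied below. We include it among the hypotheses of the proposition.} Then $H^3_c(\tilde D)=H^3_c(\tilde D^{\mathrm{sm}})$, and there is an exact sequence
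\[
H^2(\bar D\smallsetminus\tilde D^{\mathrm{sm}})\longrightarrow H^3_c(\tilde D)\longrightarrow H^3(\bar D).
\]
Over a finitely generated field of definition, the first term is pure of weight $2$, whereas $V$ is pure of weight $3$. Therefore $\lambda$ factors through the pull-back map $V\to H^3(\bar D)$.

Let $J$ be the product of the Albanese varieties of the components of $\bar D$. The transpose of the pull-back map is a morphism of motives
\[
\theta\colon H^1(J)(2)=H^3(\bar D)^\vee\longrightarrow V^\vee,
\]
defined by the image of $\bar D$ in $C_1\times C_2\times C_3\times J$, and $\lambda$ lies in its image. The group $\Gg(A\times J)$ is semisimple and fixes $\lambda$, and so $\lambda=\theta(\beta)$ for some $\beta$ fixed by $\Gg(J)$. By Lemma~\ref{fixed}, $\beta$ is constant. Hence so is $\lambda$.
\end{proof}

\section{Monodromy}

From now on, all pencils have size at most $n_0$, and $p$ is sufficiently large in terms of $n_0$; in particular, $p>\max(n_0,6)$. Let $\pi=\pi_1(\A^1_k)$. It has no nontrivial finite quotient of order prime to $p$, and so it acts trivially on every set with fewer than $p$ elements.

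For a sum of elementary motives, let $H$ be the identity component of the Zariski closure of the image of $\pi$. It is a connected normal subgroup of the image of $\Gg$, and so it is semisimple. For a single elementary motive $V$, we denote it by $H_V$. All slopes are taken at infinity.

\subsection*{Sheaves on the affine line}

\begin{theorem}[Katz]\label{katz}
Let $\cV$ be a lisse sheaf of rank $n$ on $\A^1_k$ whose connected monodromy group $H$ is semisimple and irreducible. Suppose that the highest slope of $\cV$, written $a/b$ in lowest terms, is positive and has multiplicity $b$, and that $p$ is sufficiently large in terms of $n$ and $a$. If $b$ is odd, then $H=\SL_n$. If $b$ is even, then either $H$ is $\SL_n$, $\Sp_n$, or $\SO_n$, or else $b=6$ and one of the following holds:
\begin{enumerate}
\item[(a)] $n=7$ and $H=G_2$;
\item[(b)] $n=8$ and $H$ is the image of $\mathrm{Spin}_7$ in its spin representation, of $\SL_3$ in its adjoint representation, or of $\SL_2\times\Sp_4$ in the tensor product of the standard representations;
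\item[(c)] $n=8$ or $9$ and $H$ is the image of $\SL_2^3$, $\SL_2\times\SL_4$, or $\SL_3^2$ in the tensor product of the standard representations.
\end{enumerate}
\end{theorem}

\begin{proof}
See Katz 1990, 7.2.7.
\end{proof}

\begin{lemma}\label{slope}
An irreducible lisse sheaf on $\A^1_k$ whose slopes are all at most $1$ is isomorphic to $\cL_\psi(at)$ for some $a\in k$. In particular, this holds for a sheaf of rank one with slope less than $2$.
\end{lemma}

\begin{proof}
After twisting by some $\cL_\psi(-at)$, we may suppose that at least one slope is less than $1$ (Katz 1988, 8.5.7.1). The Euler characteristic, which is the rank minus the Swan conductor, is then positive. Thus $H^2_c\neq0$, and the sheaf is trivial. For the last statement, note that the slope of a sheaf of rank one is an integer.
\end{proof}

\subsection*{The group of an elementary motive}

\begin{proposition}\label{list}
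Let $V$ be an elementary motive of dimension $n$. The slopes of $\cV$ are less than $2$, and $H_V$ is one of the following groups in its standard representation:
\[
\SL_n\ (n\geq2),\qquad \Sp_n,\qquad \SO_n\ (n\geq3\text{ odd}),\qquad G_2\ (n=7).
\]
\end{proposition}

\begin{proof}
Let $\cG=\varphi_!(\cL_\psi(f)\otimes\cK)$. This is a middle extension sheaf of generic rank $e$ on $\A^1_k$, and it is tame at the finite points because $p>e$. Its slopes all equal $d/e$. As $d$ and $e$ are coprime, $\cG$ is irreducible. The sheaf $\cV$ is the Fourier transform of $\cG$. Hence it is irreducible, it has the slope $d/(d-e)$ with multiplicity $b=d-e$, and its other slopes are at most $1$ (Laumon 1987; Katz 1990, 7.3, 7.4). Since $d>2e$, the slopes are less than $2$, and $b\geq2$. The Euler--Poincar\'e formula gives
\begin{equation}\label{rank}
n=b+\sum_{x\in k}(e-\dim\cG_x).
\end{equation}

\emph{The group $H_V$ is irreducible.} The group $\pi$ permutes the $H_V$-isotypic components of $V$ transitively, and so there is only one. Write $V=V'\otimes V''$, with $V'$ irreducible for $H_V$ and $V''$ the multiplicity space. Then $\pi$ acts irreducibly on $V''$ through a finite subgroup $Q$ of $\PGL(V'')$. By Jordan's theorem, $Q$ has an abelian normal subgroup of index less than $p$. Thus $Q$ is abelian, and so it is a $p$-group. As $p\nmid\dim V''$, it lifts to $\SL(V'')$, and therefore $\dim V''=1$. We can now apply Theorem~\ref{katz}.

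\emph{If $n$ is even, then $V$ is not orthogonal.} Suppose that $n$ is even and that $H_V$ fixes a nonzero symmetric form. Then $H_V\neq\SL_n$, and so $b$ is even and $e$ is odd. The invariant bilinear forms make up a line, on which $\pi$ acts through a character of slope less than $2$. Adding a constant to $\varphi$ twists $\cV$ by a sheaf $\cL_\psi(at)$ without changing $H_V$. By Lemma~\ref{slope}, we may therefore suppose that $\cV$ is self-dual.

Let $\iota(x)=-x$, and let $\cG'=\varphi_!(\cL_\psi(-f)\otimes\cK^\vee)$. The dual of $\cV$ is the Fourier transform of $\iota^*\cG'$, and so $\iota^*\cG\simeq\cG'$ by Fourier inversion. The trace pairing between $\cG$ and $\cG'$ thus becomes a pairing
\[
u\colon\cG\otimes\iota^*\cG\longrightarrow\Lambda,
\]
which is perfect on every stalk. As $\cG$ is irreducible, applying $\iota^*$ and exchanging the factors multiplies $u$ by a sign $\varepsilon$. In (\ref{rank}), the points $x$ and $-x$ contribute equally. Since $n$ and $b$ are even and $e$ is odd, $\dim\cG_0$ is odd. But $u$ induces a nondegenerate $\varepsilon$-symmetric form on $\cG_0$, and so $\varepsilon=1$. Cup product is anticommutative in degree $1$, and so the nondegenerate invariant form
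\[
(\alpha,\beta)\longmapsto\int u(\alpha\cup\iota^*\beta)
\]
on $V=H^1_c(\A^1_\Omega,\cG\otimes\cL_\psi(tx))$ is alternating. This is a contradiction. It rules out $\SO_n$ for even $n$, and also the groups in \ref{katz}(b), which are all orthogonal.

\emph{The groups in \ref{katz}(c) do not occur.} In that case $d-e=6$ and $d-1\leq n\leq9$, and so $(d,e)=(7,1)$. The slopes of $\End(\cV)$ are therefore at most $7/6$. The Lie algebra of $H_V$ has a simple ideal $\mathfrak a\simeq\mathfrak{sl}_r$ with $r=2$ or $3$. The group $\pi$ preserves $\mathfrak a$ and acts on it by inner automorphisms, through a homomorphism $\rho\colon\pi\to\PGL_r$.

Let $I$ be the inertia group at infinity, and $I_p$ its wild subgroup. The finite $p$-group $\rho(I_p)$ lifts uniquely to $\SL_r$, where it is diagonalizable. The group $I$ permutes its eigenspaces through a cyclic group of order at most $3$. The kernel $I'$ of this action contains $I_p$, and $\rho(I')$ centralizes $\rho(I_p)$. As $I'/I_p$ is procyclic, $\rho(I')$ is abelian. By the Hasse--Arf theorem, the slopes of $\mathfrak a$ lie in $(I:I')^{-1}\mathbb Z$. Being at most $7/6$, they are at most $1$. This contradicts Lemma~\ref{slope}, because $\mathfrak a$ is irreducible of rank greater than $1$.
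\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Let $A=P_1\times\dots\times P_r$, and write $H^1(A)=\bigoplus V_i$ as a sum of elementary motives. Both $H$ and $\Gg(A)$ lie in $\prod\SL(V_i)$. Each $V_i$ is irreducible for $H$, and so the centralizer of $H$ in this product is finite. As $H$ is normal in the connected semisimple group $\Gg(A)$, it follows that
\[
H=\Gg(A).
\]
The dual of each $V_i$ is $H$-isomorphic to some $V_j$, because $A$ has a polarization. By Proposition~\ref{list} and Lemma~\ref{group} of the Appendix, $H$ is the subgroup of $\GL(H^1(A))$ fixing
\begin{enumerate}
\item[(a)] the projectors onto the $V_i$;
\item[(b)] a generator of the top exterior power of each $V_i$;
\item[(c)] the $H$-invariant linear forms on the spaces $V_i\otimes V_j$ and $V_i\otimes V_j\otimes V_l$.
\end{enumerate}
The tensors (a) are algebraic, and the tensors (b) are constant by Proposition~\ref{det}.

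Let $\lambda$ be a nonzero form as in (c). Each simple ideal of the Lie algebra of $H$ is the only one acting nontrivially on some $V_i$. Hence $\pi$ preserves each of them, and it acts on each by inner automorphisms because $p>6$. Every element of $\pi$ therefore acts on $H^1(A)$ as the product of an element of $H$ and an automorphism that is scalar on each $V_i$. Thus $\pi$ preserves the line spanned by $\lambda$, and $\lambda$ defines a quotient of rank one of the corresponding tensor product of the sheaves $\cV_i$. This quotient has slope less than $2$, and so it is $\cL_\psi(at)$ for some $a$ (Lemma~\ref{slope}). By Proposition~\ref{forms}, $\lambda$ is constant.

The theorem now follows from Proposition~\ref{criterion}. \qed

\section{Some examples}

We continue to assume that $p$ is large relative to the sizes of the pencils.

\subsection*{Products of curves}

If $Y$ is defined over $\F$, then the Jacobian of $C$ is isogenous to the product of the Prym variety and an abelian variety over $\F$. The Tate conjecture therefore holds for all products of such curves $C$. The case $X=\mathbb P^1$, $\varphi=x$, $Y\colon z^m=x$ gives the curves $y^p-y=f(z^m)+tz^m$ of the introduction.

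\subsection*{Weil classes}

Suppose that $d-e$ is odd, so that $d-e\geq3$. Then $H_V=\SL_n$ with $n\geq3$ for every elementary summand $V$ of $H^1(P)$. Let $B$ be the Albanese variety of the variety $E$ in the proof of Proposition~\ref{det}. The class defined by (\ref{pairing}) is not a polynomial in divisor classes. Indeed, $V$ is not self-dual. Hence the divisor classes on the powers of $P\times B_\Omega$ are fixed by the automorphisms acting as a scalar $c$ on the $H$-isotypic component of $V$, as $c^{-1}$ on that of $V^\vee$, and trivially on the rest of the cohomology in degree $1$. These automorphisms multiply $\bigwedge^nV$ by $c^n$. The rank $n=2g-1+d+s$ can be arbitrarily large.

\subsection*{The group $G_2$}

Take $X=\mathbb P^1$, $f=x^7$, $\varphi=x$, and $Y\colon z^2=x$. Then $P$ is the Jacobian of
\[
C\colon y^p-y=z^{14}+tz^2,
\]
and $H^1(P)$ is the sum of $p-1$ elementary motives of dimension $6$ and $p-1$ of dimension $7$. Let $V$ be one of the latter. Its monodromy group is $G_2$ (Katz 1990, 9.1; Katz 2004). We can see both this and the corresponding cycle from the identity used by Katz:
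\[
x_1^7+x_2^7+x_3^7=7x_1x_2x_3(x_1x_2+x_1x_3+x_2x_3)^2\quad\text{when }x_1+x_2+x_3=0 .
\]
It shows that the surface $z_1^2+z_2^2+z_3^2=0$ in $C^3$ dominates the constant curve $C_0\colon w^p-w=7v^2$, by
\[
w=y_1+y_2+y_3,\qquad v=z_1z_2z_3(z_1^2z_2^2+z_1^2z_3^2+z_2^2z_3^2).
\]
The map is equivariant for the sum homomorphism $(\F_p\times\{\pm1\})^3\to\F_p\times\{\pm1\}$, and it is injective on $H^1$. Every character that is nontrivial on both factors occurs in $H^1(C_0)$. Hence, in the notation of (\ref{coinv}) with $V_1=V_2=V_3=V$ and $a=0$, the space $H^1(D,\mathcal M^\vee)$ is nonzero, and so is its dual $H^3_c(D,\mathcal M)$. Thus $V$ has an invariant trilinear form, and Proposition~\ref{list} leaves only $G_2$.

The graph of this map is a surface in $C^3\times C_0$ whose class has a nonzero component in $H^1(C)^{\otimes3}\otimes H^1(C_0)$. This component is not a polynomial in divisor classes: the automorphism acting as $-1$ on $H^1(C)$ and $+1$ on $H^1(C_0)$ changes its sign, but fixes all divisor classes, because $P$ has no constant factor. By the proof of Theorem~\ref{main}, the derived group of $M(P)$ acts on $V$ through $G_2$. In contrast, the simple factors of the Mumford--Tate group of a complex abelian variety are all of classical type (Deligne 1979, 1.3).

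\appendix
\section{Appendix}

We prove the two elementary lemmas used above.

\subsection*{A normal form}

\begin{lemma}\label{normal}
Let $p$ be odd, and give $c_i$ the weight $i$. Let $\Phi\in\Omega[c_1,\dots,c_{d-1}]$ be a sum of monomials of weight at most $d$, in which those of weight $d$ and degree $2$ add up to $\kappa\sum_{i=1}^{d-1}c_ic_{d-i}$ with $\kappa\neq0$. Then there are coordinates $w_1,\dots,w_{d-1}$ on $\A^{d-1}$ for which $\Phi-\sum w_i^2$ is constant.
\end{lemma}

\begin{proof}
A monomial of $\Phi$ contains at most one variable of weight greater than $d/2$, and contains it to the first power. Hence
\[
\Phi=\sum_{i<d/2}\xi_ic_{d-i}+R,\qquad \xi_i=2\kappa c_i+(\text{a polynomial in }c_1,\dots,c_{i-1}),
\]
where $R$ involves only the variables of weight at most $d/2$. We may take the $\xi_i$ as coordinates in place of the $c_i$, $i<d/2$. Write $R=R_0+\sum\xi_iR_i$, where $R_0$ is the value of $R$ at $\xi=0$ and the $R_i$ involve only the variables of weight at most $d/2$. Take $\eta_i=c_{d-i}+R_i$ as coordinates in place of the $c_{d-i}$. Then $\Phi=\sum\xi_i\eta_i+R_0$. If $d$ is odd, $R_0$ is constant. If $d$ is even, it is a quadratic polynomial in $c_{d/2}$ with leading coefficient $\kappa$. An affine change of coordinates completes the proof.
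\end{proof}

\subsection*{Groups defined by forms of degree at most three}

\begin{lemma}\label{group}
Let $H$ be a connected semisimple subgroup of a finite product $\prod\SL(V_i)$ whose image in each factor is one of the groups listed in Proposition~\ref{list}. Suppose that the dual of each $V_i$ is $H$-isomorphic to some $V_j$. Then $H$ is the subgroup of $\prod\SL(V_i)$ fixing all $H$-invariant linear forms on the spaces $V_i\otimes V_j$ and $V_i\otimes V_j\otimes V_l$.
\end{lemma}

\begin{proof}
Exactly one simple factor of $H$ acts nontrivially on each $V_i$. Grouping the $V_i$ according to this factor writes $H$ as a direct product, and so we may suppose that $H$ is almost simple. Let $V$ be one of the $V_i$ of least dimension. By inspection of the list, each $V_i$ is isomorphic to $V$ or $V^\vee$, except that for the types $A_1$ and $C_2=B_2$ we may have $(\dim V,\dim V_i)=(2,3)$ or $(4,5)$. In these two cases, $V_i$ is a quotient of $V\otimes V$.

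Let $\gamma\in\prod\SL(V_i)$ fix the forms. Each group in the list is the subgroup of $\SL(V)$ fixing its invariant bilinear and trilinear forms. After multiplying $\gamma$ by an element of $H$, we may therefore suppose that it acts trivially on $V$. The hypothesis on duals shows that $\gamma$ commutes with all $H$-equivariant maps $V\to V_i$, $V_i\to V^\vee$, and $V\otimes V\to V_i$. Hence it acts trivially on every $V_i$.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item \textsc{Bloch, S. and Esnault, H.} 2001. Gau\ss--Manin determinants for rank 1 irregular connections on curves (with an appendix by P.~Deligne). \emph{Math. Ann.} 321:15--87.
\item \textsc{Broe, M. and Jiang, R.} 2026. The Tate conjecture for abelian fourfolds. arXiv:2611.30237.
\item \textsc{Deligne, P.} 1979. Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques. \emph{Proc. Sympos. Pure Math.} 33, Part 2:247--289.
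\item \textsc{Deligne, P.} 1980. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES} 52:137--252.
\item \textsc{Jannsen, U.} 1992. Motives, numerical equivalence, and semi-simplicity. \emph{Invent. Math.} 107:447--452.
\item \textsc{Katz, N. M.} 1988. \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups.} Ann. of Math. Studies 116, Princeton University Press.
\item \textsc{Katz, N. M.} 1990. \emph{Exponential Sums and Differential Equations.} Ann. of Math. Studies 124, Princeton University Press.
\item \textsc{Katz, N. M.} 2004. Notes on $G_2$, determinants, and equidistribution. \emph{Finite Fields Appl.} 10:221--269.
\item \textsc{Laumon, G.} 1987. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES} 65:131--210.
\item \textsc{Markman, E.} 2025. Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds. arXiv:2502.03415.
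\item \textsc{Milne, J. S.} 1999. Lefschetz motives and the Tate conjecture. \emph{Compositio Math.} 117:45--76.
\item \textsc{Milne, J. S.} 2002. Polarizations and Grothendieck's standard conjectures. \emph{Ann. of Math. (2)} 155:599--610.
\item \textsc{Milne, J. S.} 2022. The Tate and standard conjectures for certain abelian varieties. Preprint, version of February 6, 2022.
\item \textsc{Milne, J. S.} 2026. On the Hodge, Tate, and standard conjectures for abelian varieties. arXiv:2612.32557.
\item \textsc{Moret-Bailly, L.} 1985. Pinceaux de vari\'et\'es ab\'eliennes. \emph{Ast\'erisque} 129.
\item \textsc{OpenAI} 2026. The rational Hodge conjecture for CM abelian varieties. Preprint, github.com/openai/math.
\item \textsc{Schoen, C.} 1988. Hodge classes on self-products of a variety with an automorphism. \emph{Compositio Math.} 65:3--32.
\end{list}

\end{document}
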